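\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\GG}{\mathbb{G}}
\renewcommand{\AA}{\mathbb{A}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\shU}{\mathcal{U}}
\newcommand{\Sk}{\operatorname{Sk}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Proj}{\operatorname{Proj}}
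\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}

\begin{document}

\title[Toroidal crossings and finiteness]
{Toroidal crossings and finiteness of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{14J32, 14D06, 14J33, 14E30}

\begin{abstract}
We prove that Calabi--Yau varieties with $H^2(\O)=0$ that admit a maximal
semistable or toroidal crossing degeneration form a bounded family, once
the dimension and the volume of the skeleton are bounded. Nothing is assumed
about the degree of a polarization, the topology, or the components of the
central fiber. This is the mirror image of Matsusaka's theorem. It follows
that projective maximally degenerate d-semistable spaces with a given number
of components smooth to only finitely many deformation types of Calabi--Yau
threefolds and fourfolds. In any dimension, the integral monodromy of a maximal
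semistable degeneration determines the deformation type up to finitely many
possibilities.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

By the theorems of Matsusaka and Koll\'ar \cite{KMa}, Calabi--Yau manifolds of
given dimension with a polarization of given degree fall into finitely many
families. Yau asked whether finiteness persists, at least for threefolds, if one
forgets the degree. The known positive answers rely on extra structure, such as
a fibration. We refer to Gross \cite{Gr}, Filipazzi, Hacon and Svaldi
\cite{FHS}, and Engel, Filipazzi, Greer, Mauri and Svaldi \cite{EFGMS}. Recent
preprints of Li \cite{Li} treat threefolds with a fixed underlying manifold.

Smoothing theory produces Calabi--Yau manifolds without any apparent control on
the degree. Friedman \cite{Fr83} introduced d-semistable normal crossing spaces,
and Kawamata and Namikawa \cite{KN} smoothed them. Schr\"oer and Siebert
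\cite{SS} passed from normal crossings to \emph{toroidal crossings}, for which
there are now the smoothing theorems of Gross and Siebert \cite{GS11} and of
Felten, Filip and Ruddat \cite{FFR}. The method is so flexible that two
components suffice for infinitely many topological types of non-K\"ahler
threefolds, as Hashimoto and Sano \cite{HS} discovered. Whether it can yield
infinitely many projective types is the open problem that concludes Lee's
survey \cite{Lee}.

Our first aim is to show that this cannot happen for maximal degenerations of
bounded combinatorial size. The size is measured by the lattice volume of the
\emph{skeleton}. For a semistable degeneration of $n$-folds with trivial
canonical class, this is simply the number of $(n+1)$-fold points in the central
fiber. The main result, Theorem \ref{main}, reads:
\emph{For all $n$ and $V$ there is a number $d$ with the following property.
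If a projective maximal toroidal crossing degeneration of $n$-dimensional
Calabi--Yau varieties with $H^2(\O)=0$ has volume at most $V$, then its general
fiber carries an ample invertible sheaf of degree at most $d$.}
The components of the central fiber, their gluing, and the given polarization
are arbitrary. The closest precedent seems to be the work of Friedman and
Scattone \cite{FS} on K3 surfaces, which classifies type III degenerations by the
number of triple points and a divisibility index.

The idea of the proof is to count rational points of the skeleton. Blum and Liu
\cite{BL} attach to finitely many such points a degeneration over a higher
dimensional base, which carries a torus action. We apply their construction to
all points with a fixed denominator. Each component of the most special fiber
$Z$ then gives a convex polytope whose rational points inject into the skeleton.
Comparing the two counts, we find that the components are toric and that their
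fans come from a finite list. Koll\'ar's theory of sources \cite{Ko16} and
Birkar's boundedness of Fano varieties \cite{Bi21} control how the orbits are
glued. At this point we discard the given polarization and build a new one from
the combinatorics. As in the work of Alexeev \cite{Al} and Gross and Siebert
\cite{GS06}, the obstruction lies in a second cohomology group with
coefficients in $\CC^\times$. In our case this group is finite.

Our second aim concerns mirror symmetry. Schr\"oer and Siebert proposed to view
it as a duality on the limiting data of degenerations. In the form given to this
duality in \cite{GS06}, the volume of the skeleton on one side is the degree of
the polarization on the other. Thus our theorem is the mirror of Matsusaka's,
although its proof uses no mirror. We also give a version in terms of integral
monodromy, and deduce a finiteness theorem of Shafarevich type in which no
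degree is fixed.

We do not bound the volume itself, so Yau's question remains open. By
semistable reduction and our theorem, for manifolds with a maximal degeneration
it becomes equivalent to a bound on the smallest volume occurring in each
deformation class.

\section{Degenerations and skeleta}

This section fixes the class of degenerations and records the two properties of
their skeleta that we need. We work over $\CC$ and follow \cite{KM} for
singularities of pairs. A \emph{Calabi--Yau variety} is a normal projective
variety with canonical singularities and trivial canonical sheaf.

Let $\eta$ be a rational form of top degree on a normal variety $Y$. For a prime
divisor $E$ over $Y$ put $a_\eta(E)=1+\ord_E(\eta)$. We call $\eta$
\emph{logarithmic} if $a_\eta(E)\geq0$ for all $E$. We call $E$, or any positive
multiple of $\ord_E$, a \emph{pole} if $a_\eta(E)=0$. Forms with at most simple
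poles along a normal crossing divisor on a smooth variety are logarithmic. In a
finite extension of function fields, $a_\eta$ is multiplied by the ramification
index. If $\eta$ is logarithmic and $\Div(\eta)=-D$ with $D\geq0$, then $(Y,D)$
is log canonical, and its lc places are the poles.

Let $C$ be a smooth affine curve with an \'etale function $t:C\ra\AA^1$ that has
a single zero $0\in C$. We shrink $C$ around $0$ whenever convenient. A
\emph{degeneration} is a flat projective morphism $X\ra C$ from a normal variety
whose fibers over $C^\circ=C\setminus\{0\}$ are Calabi--Yau varieties of dimension
$n$. The part $X^\circ$ over $C^\circ$ has canonical Gorenstein singularities.
Choose a generator $\Omega$ of $\omega_{X^\circ/C^\circ}$ and set
$$
F=\CC(X),\qquad \eta=\Omega\wedge dt/t.
$$
We always assume that the central fiber $X_0$ is reduced. Multiplying $\Omega$
by a power of $t$, we arrange that the minimum of $a_\eta$ over the components of
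$X_0$ is zero.

\begin{definition}
We call $X\ra C$ a \emph{toroidal crossing degeneration} if $\eta$ is logarithmic
and there is an open subset $U\subset X$, meeting the center of every pole of
$\eta$, such that $U\setminus X_0\subset U$ is a toroidal embedding without
self-intersection in the sense of \cite{KKMS}.
\end{definition}

\begin{example}
A degeneration is \emph{semistable} if $X$ is smooth and $X_0$ has simple normal
crossings. Then the definition holds with $U=X$, whether or not $K_X$ is
trivial. The same applies if $X_0$ has normal components and $X\ra C$ is locally
the monomial function defining the boundary of a Gorenstein toric variety, which
is the local model of \cite{SS}. The definition also covers minimal dlt models
with reduced central fiber, where $U$ is the simple normal crossing locus.
\end{example}

Consider the cone complex of $U$ and slice it by the condition $\ord(t)=1$. Since
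$X_0$ is reduced, we get a finite complex of lattice polytopes. Its rational
points correspond to the toroidal divisors $E$ over $U$, which are the lc places
of $(U,X_0\cap U)$. We identify them with the valuations $\ord_E/\ord_E(t)$ of $F$.
The form $\eta$ is a section of the invertible sheaf $\omega_U(X_0)$, and its zero
divisor is supported on $X_0$. Hence the poles of $\eta$ are exactly the rational
points of those cells all of whose vertices are poles. These cells form the
\emph{skeleton} $\Sk$ of Kontsevich and Soibelman, see \cite{KS} and \cite{NX}.

The degeneration is \emph{maximal} if $\dim\Sk=n$. Its \emph{volume} is the sum of
the volumes of the maximal cells of $\Sk$, normalized so that a unimodular
simplex has volume one. We write $\Sk(m)$ for the set of points of $\Sk$ with
coordinates in $\frac1m\ZZ$. Equivalently, these are the poles $v$ with $v(t)=1$
and $v(F^\times)\subset\frac1m\ZZ$. Let $C_m\ra C$ be the covering $\tau^m=t$, and
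put $F_m=F(t^{1/m})$.

\begin{lemma}
\label{skeleton}
For a maximal toroidal crossing degeneration of volume at most $V$ and all
$m\geq1$, the following hold.
\begin{enumerate}
\item[(i)] Each rational point of $\Sk$ has exactly one extension to $F_m$. For
points of $\Sk(m)$, this extension has value group $\frac1m\ZZ$.
\item[(ii)] We have $m^n/n!\leq|\Sk(m)|\leq V(2m)^n$.
\end{enumerate}
\end{lemma}

\proof
In the toric local models, passing to $U\times_CC_m$ replaces the cone over a
lattice polytope $\Delta$ by the cone over $m\Delta$. The central fiber and its
strata do not change. So the skeleton keeps its cells, and only the lattices are
refined by the factor $m$. Every extension of a pole is a pole, and (i) follows.

An $n$-dimensional lattice simplex contains at least $\binom{m+n}{n}$ points with
coordinates in $\frac1m\ZZ$. For an $e$-dimensional lattice polytope of normalized
volume $w$, the number of such points is $\sum h_i\binom{m+e-i}{e}$, where
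$h_i\geq0$ and $\sum h_i=w$ by \cite{St}. This is at most $w(m+1)^e$, whence (ii).
\qed

\section{A family with torus action}

From now until the end of Section \ref{polarizations}, we fix a maximal toroidal
crossing degeneration $X\ra C$ of volume at most $V$. We are going to replace its
central fiber by one with a large torus action. The construction is a variant of
the multi-degenerations of Blum and Liu \cite{BL}. We give a direct proof in our
setting.

Let $k\geq1$, and let $v_1,\ldots,v_r$ be all elements of $\Sk(k)$. Put
$$
S=C\times_{\AA^1}\AA^r,\qquad t=(x_1\cdots x_r)^k.
$$
This is a smooth affine variety with a single point $o$ over the origin of
$\AA^r$. The group
$$
G=\{z\in\GG_m^r\mid (z_1\cdots z_r)^k=1\}
$$
acts on $S$. Its character group is $\ZZ^r/\ZZ\rho$, where $\rho=(k,\ldots,k)$ and
the monomial $x^u$ has weight $u$. Let $T\subset G$ be the identity component. The
preimage $S^\circ$ of $C^\circ$ is a $G$-torsor. Therefore
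$W^\circ=X^\circ\times_CS$ has canonical singularities, and its function field
$$
\tilde F=F_k(x_2,\ldots,x_r)
$$
satisfies $\tilde F^G=F$ and $\tilde F^T=F_k$. The form
$$
\tilde\eta=\Omega\wedge\frac{dx_1}{x_1}\wedge\ldots\wedge\frac{dx_r}{x_r}
=\frac1k\,\eta\wedge\frac{dx_2}{x_2}\wedge\ldots\wedge\frac{dx_r}{x_r}
$$
generates $\omega_{W^\circ}$. It is logarithmic on every model of $\tilde F$ over
$S$, as one sees on the product of a normal crossing model of $F_k$ with
$(\PP^1)^{r-1}$.

\begin{lemma}
\label{invariant}
Let $w$ be a $T$-invariant divisorial valuation of $\tilde F$ that has a center on
$S$ and satisfies $w(t)=1$. Then $w$ is a pole of $\tilde\eta$ if and only if
$w|_F$ is a rational point of $\Sk$. In this case, $w$ is determined by $w|_F$ and
the numbers $w(x_i)$.
\end{lemma}

\proof
The subspaces $\{w\geq c\}$ of $F_k[x_2^{\pm1},\ldots,x_r^{\pm1}]$ are $T$-stable,
so
\begin{equation}
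\label{gauss}
w\Bigl(\sum f_ux^u\Bigr)=\min\bigl(w(f_u)+w(x^u)\bigr),\qquad f_u\in F_k.
\end{equation}
The restriction of $w$ to $F_k$ is nontrivial, hence divisorial by Abhyankar's
inequality. Let $E$ be the corresponding divisor on a smooth model, with local
equation $z$. By (\ref{gauss}), $w$ is toroidal on the product of this model with
$(\PP^1)^{r-1}$, for the boundary given by $z,x_2,\ldots,x_r$. Over the generic
point of $E$, the form $\tilde\eta$ is $z^{a_\eta(E)}$ times a generator of the log
canonical sheaf. This gives the first assertion. The second follows from
(\ref{gauss}) and Lemma \ref{skeleton}.
\qed

\medskip
For each $i$, take the divisor on a model of $F_k$ that defines $v_i$, and form
its product with the torus whose coordinates are the $x_j$ with $j\neq i$. We
obtain a $G$-invariant pole $E_i$ of $\tilde\eta$ with
$$
\ord_{E_i}|_F=kv_i,\qquad \ord_{E_i}(x_j)=\delta_{ij}.
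$$

\begin{proposition}
\label{family}
The family $W^\circ\ra S^\circ$ extends to a $G$-equivariant projective morphism
$W\ra S$, where $W$ is normal and has a $G$-linearized ample invertible sheaf
$\shL$, such that $\Div_W(x_i)=E_i$ for all $i$.
\end{proposition}

\proof
Let $L$ be an ample invertible sheaf on $X$. We first recall an estimate of Izumi
type: There is a constant $c_0$ such that
\begin{equation}
\label{izumi}
v_i(\theta)\leq c_0m
\end{equation}
for all $m\geq1$ and all $\theta\in H^0(X,mL)$ not divisible by $t$. Indeed, take a
projective resolution of $X$ on which the $v_i$ are divisors, with central fiber
$\sum b_aP_a$ and an ample divisor $A$. The vertical part of $\Div(\theta)$ is
$\sum\mu_ab_aP_a$, where all $\mu_a\geq0$ and some $\mu_a=0$. Intersecting with
$P_aA^{n-1}$ gives
$$
\sum_{a'\neq a}(\mu_{a'}-\mu_a)\,b_{a'}\,(P_{a'}P_aA^{n-1})\leq m\,(LP_aA^{n-1}).
$$
So a linear bound for $\mu_a$ yields one for each adjacent component. The central
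fiber is connected, and (\ref{izumi}) follows.

Now choose a projective resolution $W'\ra X\times_CS$ on which all $E_i$ appear,
such that the support $D$ of $\Div(x_1\cdots x_r)$ has simple normal crossings.
Write $D=\sum E_i+D'$, and denote pullbacks of $L$ again by $L$. Let
$R_m\subset H^0(W^\circ,mL)$ be the space of sections that are regular along all
$E_i$. It is $G$-stable, hence spanned by elements $\theta x^u$ with
$\theta\in H^0(X^\circ,mL)$ and $u\in\ZZ^r$. Changing $u$ by a multiple of $\rho$,
we may assume that $\theta$ is regular on $X$ and not divisible by $t$. Then
$u_i\geq-kv_i(\theta)\geq-kc_0m$. Consequently there is a constant $c$ such that
all elements of $R_m$ have order at least $-cm$ along each component of $D'$.

For small rational $\varepsilon>0$, the divisor
$\Delta=D-2\varepsilon\Div(x_1\cdots x_r)+\varepsilon D'$ is a klt boundary, and
$$
K_{W'}+\Delta\sim_\QQ B:=\Div(\tilde\eta)+D+\varepsilon D'.
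$$
Here $B\geq\varepsilon D'$, the divisor $B$ contains no $E_i$, and its part over
$S^\circ$ is exceptional over $W^\circ$. Choose a rational $\delta>0$ with
$\varepsilon/\delta>c$. Then
$$
H^0\bigl(W',m(L+B/\delta)\bigr)=R_m
$$
for sufficiently divisible $m$, and all components of $D'$ are fixed in these
linear systems. Since $L$ is semiample on $W'$ and big over $S$, the divisor
$K_{W'}+\Delta+\delta L$ has a log canonical model $W$ over $S$, by \cite{BCHM},
Theorem 1.2. Thus $W=\Proj\bigoplus R_m$, the sum running over sufficiently
divisible $m$. This provides the $G$-action and $\shL$, and shows that $W$
restricts to $W^\circ$. The map $W'\dashrightarrow W$ is a birational contraction
that contracts $D'$. So $E_i$ is the only possible component of the nonzero
divisor $\Div_W(x_i)$.
\qed

\medskip
Let $Z\subset W$ be the fiber over $o$. For $\lambda\in\ZZ_{>0}^r$ put
$|\lambda|=\sum\lambda_i$, and let $X_\lambda$ be the pullback of $W$ along the
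map $C_{k|\lambda|}\ra S$ given by $x_i=\tau^{\lambda_i}$. Its central fiber is $Z$,
and elsewhere it is the base change of $X^\circ$.

\begin{proposition}
\label{fiber}
The morphism $W\ra S$ is flat along $Z$. The scheme $Z$ is semi log canonical with
trivial dualizing sheaf, and $h^i(Z,\O_Z)=h^i(X_t,\O_{X_t})$ for general $t$. Each
$X_\lambda$ has canonical singularities, and $\Div(\eta)=-Z$ on $X_\lambda$.
\end{proposition}

\proof
On $W$ we have $\Div(\tilde\eta)=-\sum E_i$. Hence $(W,\sum E_i)$ is log canonical
and $K_W$ is trivial. As the $E_i$ are Cartier and their complement is canonical,
$W$ is canonical, in particular Cohen--Macaulay. Applying adjunction $r$ times,
we see that $x_1,\ldots,x_r$ is a regular sequence along $Z$ and that $Z$ is semi
log canonical (\cite{Ko23}, Theorem 4.54; see also \cite{BL}, Proposition 2.1).
Such singularities are Du Bois, so the numbers $h^i(\O)$ are locally constant
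\cite{KK}. The form $\Omega$ generates $\omega_{W/S}$, hence the relative
dualizing sheaf of $X_\lambda$. The latter is Cohen--Macaulay with reduced central
fiber, so it is normal, and $\Div(\eta)=-Z$. Since $\eta$ is logarithmic,
$(X_\lambda,Z)$ is log canonical and $X_\lambda$ is canonical.
\qed

\section{Toric components}

We now make the choice
$$
q=n!\,V(2n+2)^n+1,\qquad k=q^n.
$$
Phrases like \emph{bounded} and \emph{finitely many possibilities} will always
refer to bounds that depend only on $n$ and $V$. For example, $r\leq V(2k)^n$ is
bounded. We shall see that there are finitely many possibilities for the
normalization of $Z$.

For a $G$-stable closed subvariety $Y\subset Z$, let $M_Y\subset\ZZ^r$ be the group
of all $u$ whose class is the weight of a $G$-eigenfunction in $\CC(Y)^\times$. It
contains $\rho$, and its rank exceeds the dimension of a general $T$-orbit in $Y$ by
one. A rational eigenfunction on $Y$, or on $W$, is a quotient of two eigensections
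of a high power of $\shL$, because the space of possible denominators is
$G$-stable. Since $G$ is diagonalizable, such eigensections lift from $Y$ to $W$.
Lifting an eigenfunction of weight $-u$ and multiplying by $x^u$, we obtain:

\begin{lemma}
\label{lifting}
For each $u\in M_Y$ there is an $f_u\in F$ such that $f_u/x^u$ is a unit in the
local ring of $W$ at the generic point of $Y$.
\end{lemma}

Now let $Y$ be an irreducible component of $Z$, with generic point $\xi$. The ring
$\O_{W,\xi}$ is regular with parameters $x_1,\ldots,x_r$. For nonzero
$\lambda\in\QQ_{\geq0}^r$, let $w_{Y,\lambda}$ be the monomial valuation of this
ring with $w_{Y,\lambda}(x_i)=\lambda_i$, and let $v_{Y,\lambda}$ be its restriction
to $F$. Then $w_{Y,\lambda}$ is a $T$-invariant pole of $\tilde\eta$. By Lemma
\ref{invariant}, the valuation $v_{Y,\lambda}/(k|\lambda|)$ is a rational point of
$\Sk$.

\begin{proposition}
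\label{number}
The number of irreducible components of $Z$ is at most $|\Sk(kr)|$, and each of
them is $G$-stable.
\end{proposition}

\proof
Take $\lambda=(1,\ldots,1)$. The point $v_{Y,\lambda}/(kr)\in\Sk(kr)$ determines
$w_{Y,\lambda}$ by Lemma \ref{invariant}, hence its center $Y$. All $G$-translates
of $Y$ give the same point, because $G$ acts trivially on $F$.
\qed

\begin{lemma}
\label{linear}
The valuation $v_{Y,\lambda}$ and the linear form $\lambda|_{M_Y}$ determine each
other. The value group of $v_{Y,\lambda}$ is $\lambda(M_Y)$.
\end{lemma}

\proof
We have $v_{Y,\lambda}(f_u)=\lambda(u)$ for $u\in M_Y$. Conversely, write
$f\in F^\times$ as $g/g'$, where $g,g'\in\O_{W,\xi}$ are eigenfunctions of the same
weight $\chi$. Let $I$ be the smallest ideal that contains $g$ and is generated by
monomials in the $x_i$. Then $I/\mathfrak m_\xi I$ is the direct sum of the
$G$-stable lines $\CC(Y)x^u$, where $x^u$ runs over the minimal generators of $I$.
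Each coefficient of $g$ in this sum is nonzero, and is an eigenfunction of weight
$\chi-u$. The same holds for $g'$, with exponents $u'$. Thus all differences $u-u'$
lie in $M_Y$, and
$$
v_{Y,\lambda}(f)=\min_u\lambda(u)-\min_{u'}\lambda(u')
=\min_u\max_{u'}\lambda(u-u').
$$
Both assertions follow.
\qed

\medskip
Put $N_Y=\Hom(M_Y,\ZZ)$. Let $e_1,\ldots,e_r\in N_Y$ be the restrictions of the
coordinate functions of $\ZZ^r$, and let $\sigma_Y$ be the cone they generate. We
call $\varphi(\rho)$ the \emph{height} of $\varphi\in N_Y\otimes\QQ$, so each $e_i$
has height $k$. The lemma attaches distinct valuations of $F$ to the nonzero
rational points of $\sigma_Y$. The one attached to $e_i$ is $kv_i$, because
$\Div(x_i)=E_i$. This has two consequences:
\begin{gather}
\label{lower}
\text{the $e_i$ are pairwise distinct, and $\tfrac mk e_i\in N_Y$ if $v_i\in\Sk(m)$;}\\
\label{upper}
\text{$\sigma_Y\cap N_Y$ has at most $|\Sk(m)|$ points of height $m\geq1$.}
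\end{gather}
So the cone $\sigma_Y$ contains many lattice points, but not too many. We play
these facts against each other.

\begin{proposition}
\label{dense}
For each component $Y$ of $Z$, the lattice $M_Y$ has rank $n+1$, so $T$ has a
dense orbit in $Y$. There are finitely many possibilities for $M_Y\subset\ZZ^r$.
\end{proposition}

\proof
Suppose the rank is at most $n$. For $0\leq j\leq n$, let
$A_j\subset N_Y\otimes\QQ$ be the span of the $e_i$ with $v_i\in\Sk(q^j)$. These
$n+1$ spaces are nonzero and increasing, so $A_j=A_{j+1}$ for some $j<n$. Set
$m=q^j$ and $N'=N_Y\cap A_j$, and consider the vectors
$$
y_i=\tfrac mk e_i,\qquad v_i\in\Sk(qm).
$$
By (\ref{lower}), they are distinct points of $\frac1qN'$ of height $m$. The
elements of height zero in $N'$ form a lattice of rank at most $n-1$. Hence the
$y_i$ fall into at most $q^{n-1}$ classes modulo $N'$.

Choose a basis $b_1,\ldots,b_s$ of $A_j$ among the $y_i$ with $v_i\in\Sk(m)$. Then
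$s\leq n$, and $b_l\in N'$ by (\ref{lower}). For each class there is a vector
$b=\sum c_lb_l$ with $0\leq c_l<1$ such that $y_i+b\in N'$ for all $y_i$ in the
class. These sums are lattice points of $\sigma_Y$ with a common height, which is
at most $(n+1)m$. Now (\ref{upper}) and Lemma \ref{skeleton} give
$$
(qm)^n/n!\leq|\Sk(qm)|\leq q^{n-1}\,V(2n+2)^nm^n.
$$
This contradicts the choice of $q$. So the rank is $n+1$.

The nonzero maximal minors of a basis matrix for $M_Y\subset\ZZ^r$ are, up to
sign, the indices in $N_Y$ of the subgroups generated by $n+1$ independent vectors
$e_i$. Such an index counts the lattice points in a half-open parallelepiped.
These points lie in $\sigma_Y$ and have height less than $(n+1)k$. By
(\ref{upper}), the minors are bounded. They determine the saturation of $M_Y$ and
the index of $M_Y$ in it, so only finitely many lattices are possible.
\qed

\medskip
It follows that $Z$ has finitely many $T$-orbits. They are all $G$-stable, since
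$G$ acts on the dense orbit of each component by translations. Moreover, the
normalization $Y^\nu$ of a component is a projective toric variety. Its character
lattice is the image of $M_Y$ in the character group $\ZZ^r/\ZZ(1,\ldots,1)$ of $T$.
The conductor of $Z$ on $Y^\nu$ is a reduced invariant anticanonical divisor, so it
is the full toric boundary.

\begin{proposition}
\label{fans}
There are finitely many possibilities for the fan of $Y^\nu$.
\end{proposition}

\proof
Fix a ray of the fan, and let $E\subset Z$ be the image of the corresponding toric
divisor. The lattice $M_E$ has rank $n$, and its image in the character lattice of
$Y^\nu$ spans the hyperplane orthogonal to the ray. It therefore suffices to bound
the maximal minors of the saturation $M'\subset\ZZ^r$ of $M_E$.

The space $Z$ has nodes along $E$. Near a general point of $E$, the family $W$ is
thus given analytically by $yz=g$, where $g$ is independent of $y,z$ and lies in the
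ideal $(x_1,\ldots,x_r)$. For $\lambda\in\ZZ_{>0}^r$, the normal variety $X_\lambda$
then has generic transversal type $yz=\tau^\ell$ along $E$, with
$\ell\geq\min\lambda_i$. Its minimal resolution has at least $(\ell-1)/2$
exceptional divisors, allowing for an exchange of the two branches. Each is a pole
of $\eta$ on which $\tau$ has order one. By Lemmas \ref{skeleton} and
\ref{lifting}, they yield distinct points $v\in\Sk(k|\lambda|)$, and
\begin{equation}
\label{edge}
v(f_u)=\lambda(u)/(k|\lambda|)\qquad\text{for all } u\in M_E.
\end{equation}

The group $\Hom(M',\ZZ)$ is a quotient of $\ZZ^r$. Let $I\subset\{1,\ldots,r\}$
have $n$ elements, and suppose that the image of $\ZZ^I$ has finite index $\delta$.
We have to bound $\delta$. Choose representatives
$\lambda^1,\ldots,\lambda^\delta\in\ZZ^r$ for the cosets, with $|\lambda^a|=0$. For
large $m$ consider the vectors
$$
\lambda=(m,\ldots,m)+\lambda^a+\mu,\qquad \mu\in\NN^I,\quad|\mu|=m.
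$$
There are at least $\delta m^{n-1}/(n-1)!$ of them. They satisfy
$|\lambda|=(r+1)m$ and have distinct restrictions to $M_E$. Each yields at least
$m/3$ points of $\Sk(k(r+1)m)$, and by (\ref{edge}) different vectors yield
different points. Lemma \ref{skeleton} now gives
$\delta\leq3\,(n-1)!\,V(2k(r+1))^n$.
\qed

\section{Gluing along orbits}

The components of $Z$ need not be normal, and an orbit in the normalization may
map to its image by a nontrivial isogeny. In this section we bound its degree.

We use the following results of Koll\'ar (\cite{Ko16}, Theorems 1 and 10, and
paragraph 8). Let $(Y,\Delta)$ be log canonical with $K_Y+\Delta\sim_\QQ0$, and let
$Y\ra B$ be a projective surjection with connected fibers onto a normal variety.
We count the whole variety among the lc centers. Let $P\subset B$ be the image of
an lc center. On a dlt modification of $(Y,\Delta)$, the minimal lc centers with
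image $P$ are all birational over $P$. Their birational class over $P$ is the
\emph{source} of $P$, and it is invariant under crepant birational maps over $B$.
Sources are compatible with adjunction: Suppose $B=Y$, let $D$ be a component of
$\Delta$ with coefficient one, and let $P'$ be an lc center for the different on
$D^\nu$. Then the image $P$ of $P'$ is an lc center, and the sources of $P'$ and $P$
are birational over $P$.

The next lemma is a special case of Birkar's bound on Stein degrees \cite{Bi22},
which has been extended by Birkar and Qu \cite{BQ}. We include the short proof.

\begin{lemma}
\label{stein}
In the situation above, suppose that $\Delta$ is integral, $K_Y+\Delta\sim0$, and
$Y\ra B$ has relative dimension at most $n$. If the source of $B$ is generically
finite over $B$, then its degree is at most a constant $J(n)$.
\end{lemma}

\proof
We use induction on the relative dimension, the case zero being trivial. Pass to a
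$\QQ$-factorial dlt modification and then to a terminalization of the underlying
variety. The crepant boundary remains effective and integral, and one of its
components dominates $B$. Hence $K_Y$ is not pseudoeffective over $B$. By
\cite{BCHM}, Corollary 1.3.3, we may assume that there is a Mori fiber space
$Y\ra B'$ over $B$ with $Y$ terminal.

Its general fibers are terminal Fano varieties. These form a bounded family by
\cite{Bi21}, Theorem 1.1, so their anticanonical divisors have at most $\beta(n)$
components. Let $D$ be a component of $\Delta$ that dominates $B'$. For general
$b\in B$, the fiber $B'_b$ is irreducible and dominated by each component of $D_b$.
Thus $D_b$ has at most $\beta(n)$ components.

Let $D'$ be the strict transform of $D$ on a dlt modification, with Stein
factorization $D'\ra B''\ra B$. Then $\deg(B''/B)\leq\beta(n)$. The different on
$D'$ is integral and anticanonical. The minimal lc centers of $D'$ that dominate
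$B''$ represent the source of $B$. By induction, their degree over $B''$ is at most
$J(n-1)$.
\qed

\begin{proposition}
\label{isogeny}
Let $\tilde O$ be a $T$-orbit in the normalization of $Z$, and let $O\subset Z$ be its
image. Then $\tilde O\ra O$ has degree at most $J(n)$.
\end{proposition}

\proof
Let $P$ be the closure of $O$, and let $X'=X_\lambda$ for $\lambda=(1,\ldots,1)$. The
different of the log canonical pair $(X',Z)$ on each $Y^\nu$ is the toric boundary.
A toric resolution shows that an orbit closure in a toric pair is its own source.
By adjunction, $P$ is an lc center of $(X',Z)$ with source $\tilde O$.

We claim that some lc place $E$ with center $P$ has connected general fibers over
$P$. This is the usual tie breaking. Work in a small affine neighborhood of the
generic point of $P$, and take a log resolution $g$ of $Z$ and the ideal of $P$.
Let $\Theta\geq0$ be a small general perturbation of the divisor defined by this
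ideal, within the normal crossing divisor of the resolution, such that $-\Theta$ is
$g$-ample. Among the lc places on the resolution, the ratio
$\ord_E(\Theta)/\ord_E(Z)$ attains its maximum $c$ at a single $E$, and this $E$ has
center $P$. For general effective $H\sim_\QQ-\Theta$ and small $\varepsilon>0$, the
pair
$$
\bigl(X',\,(1-\varepsilon)Z+(\varepsilon/c)\,g_*(\Theta+H)\bigr)
$$
is log canonical, with $E$ as its only lc place. The connectedness theorem
(\cite{KM}, Theorem 5.48) proves the claim.

Realize $E$ on a dlt modification of $(X',Z)$. Then $E\ra P^\nu$ has connected
fibers, and the different on $E$ is integral and anticanonical. The minimal lc
centers of $E$ that dominate $P$ represent the source $\tilde O$. Now apply Lemma
\ref{stein}.
\qed

\medskip
Let $\shP$ be the finite set of $T$-orbits in $Z$, with the quotient topology. For
$O\in\shP$ let $\shM_O\subset\ZZ^r/\ZZ(1,\ldots,1)$ be the group of weights of
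$T$-eigenfunctions on $O$. These groups increase under generization, so they form a
sheaf $\shM$ on $\shP$. The closure of a one-dimensional orbit $\Gamma$ contains two
fixed points, which are distinct because $\shL$ is ample and linearized. For either
of them, say $a$, let $\chi_{\Gamma,a}$ be the generator of $\shM_\Gamma\simeq\ZZ$
whose eigenfunctions tend to zero at $a$. We call the collection
$(r,\shP,\shM,\chi_{\Gamma,a})$ the \emph{type} of $Z$.

\begin{corollary}
\label{types}
There are finitely many possibilities for the type of $Z$.
\end{corollary}

\proof
By Propositions \ref{number}, \ref{dense} and \ref{fans}, the normalization of $Z$
has a bounded number of orbits $\tilde O$, and there are finitely many possibilities
for their character lattices. The group $\shM_O$ has index $\deg(\tilde O/O)\leq J(n)$
in such a lattice.
\qed

\section{Polarizations of bounded degree}
\label{polarizations}

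So far we have no control over the degree of $\shL$. We now use $\shL$ only as a
witness that certain linear inequalities can be solved, and look for a small
solution. This is where the vanishing of $H^2(\O)$ enters.

\begin{proposition}
\label{small}
If $H^2(Z,\O_Z)=0$, then $Z$ carries an ample invertible sheaf $\shN$ whose degree
$(\shN^n)$ is bounded.
\end{proposition}

\proof
For $O\in\shP$, let $U_O\subset Z$ be the smallest $T$-stable open set containing $O$.
Some power of $\shL$ has an eigensection that vanishes on $Z\setminus U_O$ but not on
$O$. Its nonvanishing locus must be $U_O$, so $U_O$ is affine. It is connected and
reduced, and its components have dense orbits. Hence the invariant functions on
$U_O$ are constant.

It follows that the projection $p:Z\ra\shP$ has $R^ip_*\O_Z=0$ for $i>0$, and that the
weight zero summand of $p_*\O_Z$ is the constant sheaf $\CC$. Consequently
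$H^2(\shP,\CC)=0$. The cohomology of $\shP$ with constant coefficients is that of its
order complex $|\shP|$. So the group
$$
H^2(\shP,\CC^\times)=\Hom\bigl(H_2(|\shP|,\ZZ),\CC^\times\bigr)
$$
is finite. Its order $e$ depends only on the type of $Z$.

Let $\shU\subset p_*\O_Z^\times$ be the sheaf of units that are locally
$T$-eigenfunctions. The orbit $O$ is closed in $U_O$, so each eigenfunction on $O$
lifts to an eigenfunction on $U_O$. The lift has no zeros, by minimality of $U_O$.
Taking weights, we get an exact sequence
$1\ra\CC^\times\ra\shU\ra\shM\ra0$ of sheaves on $\shP$, and thus an exact sequence
\begin{equation}
\label{obstruction}
H^1(\shP,\shU)\lra H^1(\shP,\shM)\lra H^2(\shP,\CC^\times).
\end{equation}

Each $\shU$-torsor defines an invertible sheaf on $Z$. Let $\Gamma$ be a
one-dimensional orbit with fixed points $a,b$ in its closure, and let $s_a,s_b$ be
sections of the torsor over $U_a,U_b$. Then $s_b/s_a$ has weight
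$d_\Gamma\chi_{\Gamma,a}$ on $\Gamma$, where $d_\Gamma$ is the degree of the invertible
sheaf on the closure of $\Gamma$. Since $\shM_a=\shM_b=0$, the same rule makes sense
for $\shM$-torsors. In this way the degree factors through a homomorphism
$$
\deg_\Gamma:H^1(\shP,\shM)\lra\ZZ
$$
that depends only on the type.

Replace $\shL$ by a globally generated power. Its nowhere vanishing local
eigensections then form a $\shU$-torsor. Hence there are classes
$\zeta\in H^1(\shP,\shM)$ with $\deg_\Gamma(\zeta)>0$ for all $\Gamma$. For each of the
finitely many types that occur, we choose one such class $\zeta$ once and for all.

By (\ref{obstruction}), the class $e\zeta$ lifts to $H^1(\shP,\shU)$. We obtain an
invertible sheaf $\shN$ on $Z$ with positive and bounded degrees $e\deg_\Gamma(\zeta)$.
By Proposition \ref{isogeny}, its pullback to each $Y^\nu$ has positive and bounded
degrees on all toric curves. Such a sheaf is ample. By Proposition \ref{fans}, there
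are finitely many possibilities for the resulting polarized toric variety. So $\shN$
is ample, and its degree is bounded by Proposition \ref{number}.
\qed

\medskip
We come to the main result of this paper.

\begin{theorem}
\label{main}
For all $n,V\geq1$ there is an integer $d=d(n,V)$ with the following property. Let
$X\ra C$ be a maximal toroidal crossing degeneration of $n$-dimensional Calabi--Yau
varieties, of volume at most $V$, and suppose that $H^2(X_t,\O_{X_t})=0$ for general
$t$. Then all but finitely many fibers carry an ample invertible sheaf of degree at
most $d$.
\end{theorem}

\proof
We have $H^2(Z,\O_Z)=0$ by Proposition \ref{fiber}. Let $\shN$ be as in Proposition
\ref{small}, and regard $Z$ as the central fiber of some $X_\lambda$. The obstructions
to extending $\shN$ over the infinitesimal neighborhoods of $Z$ lie in $H^2(Z,\O_Z)$.
By Grothendieck's existence theorem, $\shN$ extends to an ample invertible sheaf on
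the base change of $X_\lambda$ to $\CC[[\tau]]$. So the base change of $X$ to
$\CC((\tau))$ has an ample invertible sheaf of degree $(\shN^n)$. This sheaf is defined
and ample over a finitely generated $\O(C^\circ)$-subalgebra of $\CC((\tau))$. The
spectrum of this algebra dominates $C$, and we specialize to its closed points.
\qed

\begin{corollary}
\label{finite}
For fixed $n$ and $V$, the general fibers of the degenerations in Theorem \ref{main}
belong to a bounded family. The smooth ones form finitely many deformation types,
hence finitely many diffeomorphism types.
\end{corollary}

\proof
Calabi--Yau varieties of given dimension with an ample invertible sheaf of bounded
degree form a bounded family. This is \cite{KMa} in the smooth case and
\cite{Bi23}, Corollary 1.6 in general.
\qed

\section{Smoothings of d-semistable spaces}

We now turn to the setting of Friedman and of Kawamata and Namikawa. Let $X_0$ be a
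connected projective simple normal crossing space of dimension $n$, with trivial
dualizing sheaf and $H^2(X_0,\O_{X_0})=0$. By a \emph{smoothing} of $X_0$ we mean a
nearby fiber in a proper flat family over a disc with central fiber $X_0$ and smooth
total space. The existence of such a family forces $X_0$ to be d-semistable. We call
$X_0$ \emph{maximally degenerate} if it has an $(n+1)$-fold point.

\begin{theorem}
\label{smoothings}
Fix $n$ and $V$. The smoothings of all maximally degenerate spaces $X_0$ as above with
at most $V$ points of multiplicity $n+1$ form finitely many deformation types.
\end{theorem}

\proof
Since $H^2(X_0,\O_{X_0})=0$, an ample class on $X_0$ extends to the family. After
shrinking, the family is therefore induced by a map from the disc to an irreducible
component $H$ of a Hilbert scheme. By Artin approximation \cite{Ar}, there is a map
$(C,0)\ra H$ from a smooth algebraic curve that agrees with it modulo $t^2$. The
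resulting family $X\ra C$ has central fiber $X_0$. Its total space is smooth along
$X_0$, because embedding dimensions are determined modulo $t^2$. Its general fiber is
deformation equivalent to the given smoothing, as both are smooth members of $H$.

The function $h^n(\O)=h^0(\omega)$ is constant near $0$ by \cite{KK}. So a generator of
$\omega_{X_0}$ lifts, and $K_X$ is trivial after shrinking $C$. The skeleton is then the
full dual complex of $X_0$. It is pure of dimension $n$ (\cite{NX}, Section 4.1), so
its volume is the number of $(n+1)$-fold points. Now apply Corollary \ref{finite}.
\qed

\medskip
Intersections of components may be disconnected, so the number of components does
not obviously bound the number of $(n+1)$-fold points. In low dimensions it does.

\begin{corollary}
Let $n=3$ or $n=4$, and fix $N$. The smoothings of all maximally degenerate spaces
$X_0$ as above with at most $N$ irreducible components form finitely many deformation
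types.
\end{corollary}

\proof
Let $f_j$ be the number of strata of codimension $j$ in $X_0$. It suffices to show
$f_n\leq n!\,f_0$. By purity of the dual complex, each stratum contains an $(n+1)$-fold
point. So it is rationally connected (\cite{KX}, Proposition 19) and has $\chi(\O)=1$.
This gives $\chi(\O_{X_0})=\sum(-1)^jf_j$. Each curve stratum contains exactly two point
strata, whence $2f_{n-1}=(n+1)f_n$. Since $X_0$ has degree zero on such a curve, its
self-intersection numbers in the $n$ adjacent surface strata add up to $-2$.

Each surface stratum is a rational surface with an anticanonical cycle $\sum D_i$. Its
charge $12-\sum(3+D_i^2)$ is nonnegative, see \cite{Fr15}. Summing over all surface
strata yields
$$
12f_{n-2}\geq3\tbinom{n+1}{2}f_n-(n+1)f_n.
$$
For $n=3$ this reads $12f_1\geq14f_3$. Serre duality gives $\chi(\O_{X_0})=0$, hence
$f_0=f_1-f_3\geq f_3/6$. For $n=4$ it reads $12f_2\geq25f_4$. The anticanonical boundary
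of each threefold stratum has $\chi(\O)=2$, so $2f_1=3f_2-6f_3+10f_4$. Consequently
$f_0=\chi(\O_{X_0})+f_2/2-f_4$. Here $\chi(\O_{X_0})$ equals $2$ if the smoothing has
$h^1(\O)=0$, and $0$ otherwise. Thus $f_0\geq f_4/24$.
\qed

\section{Monodromy and mirror symmetry}

In this last section we replace the volume by a topological invariant. Let $X\ra C$ be
a semistable degeneration of Calabi--Yau manifolds, and let $\Phi$ be the monodromy
around $0$ on $H^n(X_t,\ZZ)$ modulo torsion. It is unipotent, and the degeneration is
maximal if and only if $(\Phi-1)^n\neq0$, by \cite{NX}, Theorem 4.1.10. In this case let
$\kappa$ be the largest integer that divides the endomorphism $(\Phi-1)^n$. We call
$\kappa$ the \emph{mirror degree}. The name reflects the expectation that $\Phi$
corresponds to the tensor product with an ample invertible sheaf on the mirror, whose
degree would then be $\kappa$.

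\begin{proposition}
\label{volume}
The volume of a maximal semistable degeneration is at most its mirror degree.
\end{proposition}

\proof
The skeleton is pure of dimension $n$ by \cite{NX}, Section 4.1. So its volume counts
those $(n+1)$-fold points of $X_0$ at which all components are poles of $\eta$. At an
arbitrary $(n+1)$-fold point $p$, choose coordinates with $t=z_0\cdots z_n$, and let
$\gamma_p\in H_n(X_t,\ZZ)$ be the class of the torus $|z_0|=\ldots=|z_n|$. The
Picard--Lefschetz formula for semistable degenerations (\cite{Cl}, \cite{Ste}) gives
$$
\bigl\langle(\Phi-1)^n\alpha,\beta\bigr\rangle=\pm\sum_p\alpha(\gamma_p)\,\beta(\gamma_p),
\qquad\alpha,\beta\in H^n(X_t,\ZZ).
$$
The rank of $(\Phi-1)^n$ is the dimension of the weight $2n$ quotient of the limit mixed
Hodge structure. This quotient has type $(n,n)$, so its dimension is at most
$h^{n,0}=1$. Since $\sum\gamma_p\otimes\gamma_p$ is semidefinite, we infer that
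$\gamma_p=c_p\gamma$ modulo torsion, for a primitive class $\gamma$ and integers $c_p$.
Poincar\'e duality gives $\kappa=\sum c_p^2$.

If all components through $p$ are poles, then near $p$ the form $\Omega$ is a unit times
$dz_1/z_1\wedge\ldots\wedge dz_n/z_n$. Its integral over $\gamma_p$ is nonzero for small
$t$. Hence $c_p\neq0$ for these points.
\qed

\medskip
Together with Corollary \ref{finite}, this proves:

\begin{theorem}
\label{mirror}
Fix $n$ and $\kappa$. The $n$-dimensional Calabi--Yau manifolds with $H^2(\O)=0$ that are
fibers of a maximal semistable degeneration of mirror degree at most $\kappa$ form
finitely many deformation types. In particular, only finitely many deformation types
share the integral monodromy matrix of such a degeneration.
\end{theorem}

Finiteness statements of Shafarevich type for Calabi--Yau manifolds usually fix a
Hilbert polynomial, which bounds the fibers from the outset. In the presence of a
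maximal semistable degeneration, a bound on one Betti number suffices for this purpose.

\begin{corollary}
Fix integers $n,b$ and a smooth connected algebraic curve $B$. Consider the smooth
projective families over $B$ of $n$-dimensional Calabi--Yau manifolds with $H^2(\O)=0$
and $b_n\leq b$ that extend to a maximal semistable degeneration at some puncture of
$B$. Their fibers form finitely many deformation types.
\end{corollary}

\proof
By Deligne's theorem \cite{De}, only finitely many rational representations of
$\pi_1(B)$ of dimension at most $b$ come from polarizable integral variations of Hodge
structure. They are semisimple, so each contains finitely many invariant lattices up to
isomorphism, by the Jordan--Zassenhaus theorem. Hence the mirror degrees at the
punctures take finitely many values, and Theorem \ref{mirror} applies.
\qed

\end{document}
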